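# Analyticity of the critical temperature in the long-range Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical temperature of the Ising ferromagnet on $\mathbb Z^d$ with couplings decaying as $|x|^{-d-\alpha}$, $0<\alpha<\min(2,d/2)$, is a real-analytic function of any finite set of its couplings. No coupling is assumed small or spread out, and Dyson's chain is included. Correlation inequalities control the truncated models at real parameters. A maximum principle for ratios of partition functions then carries a zero-free region for complex parameters through all length scales.

## 1 Statement and notation

On the square lattice, Onsager's relation $\sinh(2\beta J_1)\sinh(2\beta J_2)=1$ locates the critical point. The free energy is singular on this curve, but the curve itself is analytic. Cimasoni and Duminil-Copin [CD] find an algebraic equation in the variables $\tanh\beta J_e$ for every doubly periodic planar graph.

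The theory of critical phenomena assumes such regularity in general. It is part of Griffiths' smoothness postulate [Gri], and it is implicit whenever the critical surface is treated as a stable manifold. Proofs have needed special structure or a small parameter. Giuliani, Greenblatt and Mastropietro [GGM] obtain an analytic critical temperature for small finite-range perturbations of the planar model. Rigorous renormalization constructs the critical point of hierarchical models [BS] and of weakly coupled $\varphi^4$ fields [GK, FMRS]. For a general ferromagnet, Griffiths' inequalities make $\beta_c$ locally Lipschitz in the positive couplings, and strict monotonicity is studied in [BGK]. Analyticity theorems for the pressure, such as [Ott], apply away from the critical surface and do not describe its regularity.

Let $D\subset\mathbb Z^d\setminus\{0\}$ be finite and symmetric. Given positive numbers $\mathbf J=(J_x)_{x\in D}$ with $J_x=J_{-x}$, put
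$$J(x)=J_x\quad(x\in D),\qquad J(x)=|x|^{-d-\alpha}\quad(x\notin D\cup\{0\}).$$
Consider the Gibbs weight $\exp(\beta\sum_{\{x,y\}}J(x-y)\sigma_x\sigma_y)$ with free boundary conditions. Write $G(x)=\langle\sigma_0\sigma_x\rangle$, $\chi=\sum_xG(x)$ and
$$\beta_c(\mathbf J)=\sup\{\beta:\chi<\infty\}.$$
This is also the threshold for spontaneous magnetization [ABF]. It is positive and finite in the range below; for $d=1$ finiteness is Dyson's theorem [Dys].

**Theorem 1.1.** *Let $d\ge1$ and $0<\alpha<\min(2,d/2)$. For every $D$, the function $\mathbf J\mapsto\beta_c(\mathbf J)$ is real analytic on the set of all positive couplings.*

We know of no earlier proof even of differentiability for these models. Finite-range models in $d\ge3$, the remaining values of $\alpha$, and the dependence on $\alpha$ itself are not covered.

**Where does the range of $\alpha$ come from?** Remove the interactions longer than $R$. At $\beta_c$ the resulting model has susceptibility of order $R^\alpha$. Its correlation length is of order $R$ when $\alpha<2$, and its dimensionless quartic coupling $R^{2\alpha-d}$ vanishes when $\alpha<d/2$. This is the mean-field regime studied by Aizenman and Fernández [AF2] and Panis [Pan]. Although the quartic coupling vanishes, its sign is needed to keep large fields under control.

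We construct holomorphic approximations to $\beta_c$ on a ball that does not depend on $R$. Section 3 treats the real critical point, following the susceptibility of truncated models as Hutchcroft [Hut] does for percolation. Sections 4 and 5 pass from one scale to the next at complex parameters. The separation into small and large fields goes back to [GK, BY], and the integration over sublattices of blocks to [OP]. Section 6 starts the induction and Section 7 tunes the temperature.

Constants $c,C$ may depend on $d,\alpha,D$ and on the point near which analyticity is being proved. They do not depend on the scale or the volume.

## 2 Preliminaries

For a ferromagnet at zero field, the inequalities of Lebowitz [Leb] and Aizenman [Aiz] state that
$$-2\sum_wG_{xw}G_{yw}G_{uw}G_{vw}\le\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle-G_{xu}G_{yv}-G_{xv}G_{yu}\le0.\tag{2.1}$$
By the upper bound, adding couplings $\beta J'\ge0$ replaces $G$ by at most $\sum_{k\ge0}G(\beta J'G)^k$.

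Ding, Song and Sun [DSS, Corollary 1.3] prove that $0\le\langle\sigma_x;\sigma_y\rangle_H\le G_{xy}$ in arbitrary real fields $H$. As in [BCS, Lemma 4.2], we apply this after choosing $H_y$ so that $\sigma_y$ has mean zero. The covariance is then half the effect on $\langle\sigma_x\rangle$ of flipping a pinned $\sigma_y$. Hence, for real fields,
$$|\langle\sigma_x\rangle_H-\langle\sigma_x\rangle_{H'}|\le2\sum_{y:\,H_y\ne H'_y}G_{xy}.\tag{2.2}$$

**Truncation.** Choose a smooth radial $\psi\ge0$ supported in $\{|x|\le1/2\}$, and set
$$\Gamma_{a,b}(x)=\int_a^b\rho^{-d-\alpha}(\psi*\psi)(x/\rho)\,\frac{d\rho}\rho,\qquad\mu_R=\sum_{x\in\mathbb Z^d}\Gamma_{R,\infty}(x)\asymp R^{-\alpha}.$$
Normalize $\psi$ so that $\Gamma_{0,\infty}(x)=|x|^{-d-\alpha}$. The kernel $\Gamma_{a,b}$ is the covariance of
$$\zeta(x)=\int_{\mathbb R^d\times(a,b)}\rho^{-d-\alpha/2}\,\psi((x-y)/\rho)\,dW(y,\rho),\tag{2.3}$$
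where $W$ is white noise for $dy\,d\rho/\rho$. For large $R$, the couplings $J_R=J-\Gamma_{R,\infty}$ are nonnegative and have range at most $R$.

Fix $\mathbf J_0$, and write $t=(\beta,\mathbf J)$ and $t_0=(\beta_c(\mathbf J_0),\mathbf J_0)$. On a torus, for complex $t$ near $t_0$, define
$$F_R(u)=\sum_\sigma\exp\Big(\beta\sum_{\{x,y\}}J_R(x-y)\sigma_x\sigma_y+\sqrt\beta\,u\cdot\sigma\Big).$$
The pairing $u\cdot v=\sum_xu_xv_x$ is bilinear. Up to a nonzero constant, $F_{R'}(u)=\mathbb EF_R(u+\zeta)$, where $\zeta$ has covariance $\Gamma_{R,R'}$. Put
$$T=\nabla\log F_R,\qquad Q=DT(0),\qquad X=\sum_xQ(x)=\beta\chi_R,\qquad m=1/X-\mu_R .$$
For an entire $f$ of exponential growth and a centred Gaussian $\zeta$ of covariance $\Gamma$, shifting the contour gives
$$\mathbb Ef(y-\Gamma a+\zeta)=e^{-a\cdot\Gamma a/2}\,\mathbb E[f(y+\zeta)e^{-a\cdot\zeta}].\tag{2.4}$$

**Notation.**

1. The scales are $R=R_j=2^{j^5}$, with $j$ large. Unprimed quantities belong to scale $j$ and primed ones to scale $j+1$. We write $F=F_R$, $\mu=\mu_R$, $\Gamma=\Gamma_{R,R'}$, $L=R'/R$ and $\Lambda=\mu/\mu'\asymp L^\alpha$.
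2. With $\theta=\min(\alpha,2-\alpha,d-2\alpha)/100$,
$$\varepsilon=R^{-\theta},\quad h=\varepsilon\mu^{3/2},\quad q=\varepsilon^{11/4}/\mu,\quad\ell=j^{10}R,\quad\iota=(\mu R^{-d})^{1/2}.$$
The standard deviation of $\zeta(x)$ is at most $C\iota$, and $\iota\le C\varepsilon^{49}h$.
3. $A\lesssim B$ means $A\le L^CB$. Such factors are smaller than any power of $1/\varepsilon$. A quantity is *negligible* if it is at most $R^Ce^{-j^6}$.
4. $\|\cdot\|$ is the supremum norm or its operator norm. Distances between sets are taken in the supremum metric.
5. The *mass* of a kernel is its sum. A kernel $P\ge0$ at scale $j$ has *length* $\xi$ if $\sum_xP(x)e^{|x|/\xi}\le2/\mu$.
6. A map $T$ is *local at range $r$* if $T(u)_x-T(\tilde u)_x$ is negligible whenever $u=\tilde u$ within distance $r$ of $x$.

We run through finitely many scales $j\le k$. The torus is chosen large depending on $k$, with side divisible by each $4\ell_j$. No constant depends on $k$.

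We need two facts from complex analysis.

**Lemma 2.1.** *Let $f$ be holomorphic on a product of Euclidean balls with real centres. If $|f|\le1$, and $|f|\le\eta\le1$ at real points, then $|f|\le\eta^{\delta/2}$ on the product of the balls shrunk by the factor $1-\delta$.*

*Proof.* Let $p$ be a nonreal point of a shrunken ball. The complex line through $p$ and $\bar p$ meets the full ball in a disc invariant under conjugation, in which $p$ has relative radius at most $1-\delta$. A real Möbius map and a dilation therefore give a holomorphic map from the unit disc to the ball which is real on $(-1,1)$ and sends $i(1-\delta)$ to $p$. For real $p$ use a constant map. Do this in every factor and apply the two-constants theorem in the upper half-disc. The diameter has harmonic measure $1-\frac4\pi\arctan(1-\delta)\ge\delta/2$. ∎

For a domain $\Omega\ni0$, let $\Delta(\omega)$ be any bound such that
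$$|\varphi(\omega)-\varphi(0)|\le\Delta(\omega)(1-|\varphi(0)|)$$
for all holomorphic $\varphi$ with $|\varphi|\le1$. In a unit polydisc, the Schwarz–Pick lemma allows $\Delta(\omega)=4\|\omega\|$ for $\|\omega\|\le1/2$. By chaining, $\Delta(\omega)=e^{C(1+\|\omega\|/\delta)}$ is allowed if $\Omega$ contains the $\delta$-neighbourhood of the segment $[0,\omega]$.

Let $\Phi$ be holomorphic and zero-free on $\prod_i\Omega_i$. A holomorphic $g$ on $\Omega_i$ is a *section* if, for each $\omega$, the value $g(\omega)$ lies in every closed disc containing all the ratios $\Phi(\omega,\omega')/\Phi(0,\omega')$. Here $\omega'$ denotes the other variables.

**Lemma 2.2** (Maximum principle). *Let $\kappa_i$ be compactly supported complex measures on $\Omega_i$, with product $\kappa$. Suppose that every section satisfies*
$$\int\Delta\,|g|\,d|\kappa_i|<\Big|\int g\,d\kappa_i\Big|.\tag{2.5}$$
*Then $\int\Phi\,d\kappa\ne0$, and $|\int\Phi\varphi\,d\kappa|\le|\int\Phi\,d\kappa|\sup|\varphi|$ for every holomorphic $\varphi$.*

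*Proof.* For one variable and $|\varphi|\le1$, write $\varphi=\varphi(0)+(\varphi-\varphi(0))$ and use (2.5). Now suppose both conclusions hold for integration over a set of variables, for all values of the others. Apply them to $\varphi=\Phi(\omega,\cdot)/\Phi(0,\cdot)-c$. This shows that the partial integral, divided by its value at $\omega=0$, is a section in the next variable. The one-variable case completes the induction. ∎

## 3 The real critical point

**Lemma 3.1.** *At $t_0$, in infinite volume and for large $R$,*
$$|m|\le C\mu_RR^{2\alpha-d},\qquad|\nabla_tm|\le C,\qquad\partial_\beta m\le-c.\tag{3.1}$$
*Moreover, there is $\lambda>0$ such that $s\ge T(s)/X+16\lambda T(s)^3$ in every constant field $s>0$.*

*Proof.* If the dimensionless couplings increase at rate $A(x)\ge0$, summing (2.1) gives
$$\sum_{x\ne0}A(x)(1-G*G(x))\le-d(1/\chi)\le\sum_{x\ne0}A(x).\tag{3.2}$$
The kernel $\dot\Gamma=-\partial_R\Gamma_{R,\infty}$ has mass $|\dot\mu|\asymp R^{-\alpha-1}$ and is at most $CR^{-d}|\dot\mu|$. Thus
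$$|\dot\mu|(1-CR^{-d}\chi_R^2)\le-\partial_R(1/X)\le|\dot\mu|.\tag{3.3}$$

The function $\Theta(\beta)=\sup_{R\ge R_*}X\mu_R$ is continuous on $[\beta_c/2,\beta_c)$, and it starts below $2$ if $R_*$ is large. When $\Theta\le3$, integrating (3.3) gives $1/X\ge\mu_R(1-CR^{2\alpha-d})$, so that $\Theta\le2$. This bound therefore holds up to $\beta_c$, and at $\beta_c$ by monotone convergence. Since $\chi(\beta_c)=\infty$, the upper bound in (3.3) gives $1/X\le\mu_R$. This proves the first estimate.

By (2.1), $\|\partial_RG\|_2\le C\chi_R^2\|\dot\Gamma\|_2\le CR^{\alpha-d/2-1}$. Hence the untruncated critical model has a finite bubble $B=\sum_xG(x)^2$, and $G*G(x)\to0$ at infinity. The second estimate is the upper bound in (3.2). For the third, use Griffiths' inequality to keep only $A=\Gamma_{\rho,2\rho}\le J_R$, with $\rho$ large and fixed.

Let $M(H)$ be the magnetization in the dimensionless field $H$. The inequality of Aizenman and Fernández [AF1] gives
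$$-M''\ge c\tanh H\,(M')^4\qquad\text{whenever }M\ge2B\tanh H,$$
where $c$ depends only on upper bounds for the bubble and for $\beta\sum_xJ_R(x)$. By concavity, $M\ge2BH$ holds on an interval starting at zero. On it, the inverse function satisfies $H'(M)\ge(\chi^{-3}+cH^2)^{1/3}$. This yields $H\ge M/\chi$ and $H\ge cM^3$, and then $H'\ge1/\chi+cM^2$. Beyond that interval, $H\ge M/(2B)\ge M/\chi+M^3/(4B)$. ∎

For fixed $R$, a finite susceptibility implies exponential decay uniformly on large tori [Sim], so the torus quantities converge. The convergence of $1/\chi_R$ is locally uniform in real $t$, because (3.2) makes these functions uniformly Lipschitz. The ratio of the torus magnetization to its limit is at most $1+o(1)$ uniformly in $s>0$; near zero, use $T(s)\le Xs$. Thus on our torus (3.1) holds, and
$$s\ge(1-\varepsilon^3)\mu T(s)+8\lambda T(s)^3.\tag{3.4}$$

**Lemma 3.2.** *Let $P\ge0$ be an even kernel with mass $(1+O(\varepsilon))/\mu$ and length $\xi$. Then $P(1-\Gamma P)^{-1}$ has length $C\max(R',\Lambda^{1/2}\xi)$ at scale $j+1$.*

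*Proof.* Lift the kernels symmetrically to $\mathbb Z^d$ and multiply them by $e^{a\cdot x}$, where $|a|\le c/\max(R',\Lambda^{1/2}\xi)$. By evenness, the mass of $P$ grows by at most $C\xi^2|a|^2/\mu$. The mass $\mu-\mu'$ of $\Gamma$ grows by at most $C\mu'R'^2|a|^2$. The product of the new masses is at most $1-1/(2\Lambda)$, so the Neumann series has exponential moment at most $C/\mu'$. Its mass is $(1+o(1))/\mu'$. Hölder's inequality reduces the constant to $2$ after the length is multiplied by a constant. ∎

We have $\Lambda^{1/2}=o(L)$, and $Q'\le Q(1-\Gamma Q)^{-1}$ for real $t$. Hence at $t_0$ the kernel $Q$ has length $CR$ for all large $j$.

**Locality by shrinking.** A *parameter domain* is a product of balls as in Lemma 2.1, with a holomorphic map to a small neighbourhood of $t_0$ that sends real points to real points. Suppose that $Q$ has length $jR$ at its real points. By (2.2), altering a real field beyond distance $\ell/2$ from $x$ changes $T_x$ by at most $R^Ce^{-j^9/2}$. If $T$ is bounded for complex parameters and a polydisc of fields, Lemma 2.1 makes it local at range $\ell/2$ once all radii are multiplied by $1-j^{-2}$. We call this *shrinking*, and use it a bounded number of times at each scale.

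The next proof uses complex Langevin dynamics; compare [Par, CDa].

**Lemma 3.3.** *At $t_0$, $F$ is zero-free on the tube $\|\operatorname{Im}u\|\le y_j:=c^j\mu^{3/2}$, and $\|DT\|\le C/\mu$ there. Moreover,*
$$F'(u-\Gamma T(u))\ne0,\qquad\|T'(u-\Gamma T(u))-T(u)\|\le\varepsilon^{10}h/\mu\qquad(\|u\|\le h/2).\tag{3.5}$$

*Proof.* Suppose that a translation-invariant ferromagnet is zero-free on a tube of width $y$, with $\|\operatorname{Im}T\|\le AXy$ there and $A\ge1$. The Borel–Carathéodory inequality gives $\|DT\|\le CAX$ on the half tube. For real fields $\|DT\|\le X$ by [DSS], and $\operatorname{Re}DT$ is even in $\operatorname{Im}u$. Hence, on the tube of width $s\le y/4$,
$$\|\operatorname{Re}DT\|\le X_s:=X(1+CAs^2/y^2),\qquad\|\operatorname{Im}T\|\le X_ss.$$

Add a nonnegative, positive semidefinite kernel $\Gamma$ of mass $\gamma$, where $\tau=1-\gamma X>0$. Take $s=cy\sqrt{\tau/A}$, so that $X_s\le2X$ and $\gamma X_s\le1-3\tau/4$. For $\|\operatorname{Im}u\|\le\tau s/2$, put
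$$S(\xi)=\tfrac12\xi\cdot\xi-\log F(u+\Gamma^{1/2}\xi),\qquad d\xi=-\nabla S\,dr+\sqrt2\,dB_r,$$
with real Brownian motion and a nearly real initial value. The field $\zeta=\Gamma^{1/2}\xi$ has drift $-\zeta+\Gamma T(u+\zeta)$. Thus $\|\operatorname{Im}\zeta\|\le\gamma X_ss$, and $u+\zeta$ stays in the tube of width $s$. Since $\operatorname{Re}D^2S\ge3\tau/4$, solutions with the same noise approach each other exponentially.

Let $\varphi$ be holomorphic with bounded derivatives on the region visited. Then $\mathbb E^\xi\varphi(\xi_r)$ is holomorphic in the initial value and solves the backward equation for $\nabla^2-\nabla S\cdot\nabla$. Integration by parts shows that its integral against $e^{-S}d\xi$ over real $\xi$ is constant in $r$. Consequently
$$\int\varphi e^{-S}=\mathbb E\varphi(\xi_r)\int e^{-S}+o(1)\qquad(r\to\infty).$$
Choosing a plane wave for which the left side is nonzero gives $\int e^{-S}\ne0$. The new gradient is $\lim_r\mathbb ET(u+\zeta_r)$. So the new model is zero-free on a tube of width $c\tau^{3/2}y/\sqrt A$, with $A$ replaced by $4X/(\tau X_{\rm new})$.

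Starting from independent spins, finitely many such steps reach a fixed large scale. Each adds a small fraction of $J_R$, made positive semidefinite by a diagonal term. Thereafter take one step per scale. By (3.1), $\tau\sim1/\Lambda$ and the new $A$ is at most $5$. This proves the first assertion.

For (3.5), first take $u$ real and run the dynamics at $u'=u-\Gamma T(u)$. The field $Z=u'+\zeta-u$ has drift $-Z+\Gamma(T(u+Z)-T(u))$. Start it at zero. Since $0\le DT\le Q$ entrywise, Duhamel's formula gives $\sup_{x,r}\mathbb E|Z_x|\le C\iota/\tau$. The difference in (3.5) is therefore $\lesssim\varepsilon^{49}h/\mu$. For complex $\|u\|<h$, the point $u'$ lies in the next tube and the difference is $\lesssim h/\mu$. Apply Lemma 2.1 with $\delta=1/2$. ∎

## 4 Small fields

At a fixed large scale $j_1$, put $K=Q(t_0)/(\mu X(t_0))$, and continue by $K'=K(1-\Gamma K)^{-1}$. These kernels do not depend on $t$. They are nonnegative and positive semidefinite, with mass $1/\mu$ and length $CR$.

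Let $-g/\mu^4$ be the coefficient of $s^3$ in $T(s)$ for constant fields $s$, and write
$$T(u)=Ku-gK(Ku)^3+E(u),\tag{4.1}$$
where the cube is pointwise. The map $E$ is odd, and its cubic Taylor term vanishes on constant fields.

**Lemma 4.1.** *Suppose that $F\ne0$ and $\|E(u)\|\le\eta\|u\|/\mu$ for $\|u\|<h$, where $\eta\lesssim\varepsilon^2$, $|g|\lesssim1$ and $|m|\le\varepsilon^4\mu$. Suppose also that $T$ is local at range $\ell$ for $\|u\|\le h/2$, and that (3.5) holds.*

*Then every $u'$ with $\|u'\|<3h'$ equals $u-\Gamma T(u)$ for some $\|u\|\le h/2$, and*
$$\|E'(u')\|\le(L^{-50\theta}\eta+\varepsilon^{7/2})\|u'\|/\mu',\qquad|g'-g|\le\varepsilon,\qquad|m'-m|\le\varepsilon^9\mu.$$

*Proof.* Put $V=(1-\Gamma K)^{-1}$, so that $\|V\|=\Lambda$ and $K'=KV$. The equation for $u$ is $u=Vu'+V\Gamma(T(u)-Ku)$. It is solved by contraction, since $\|Vu'\|\le3\Lambda^{-1/2}h$. Substituting in (3.5) and using the Schwarz lemma gives
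$$T'(u')=K'u'-gK'(K'u')^3+VE(Vu')+\mathcal R(u'),\qquad\|\mathcal R(u')\|\lesssim\varepsilon^4\|u'\|/\mu.$$
The cubic coefficient on constants gives $|g'-g|\lesssim\varepsilon^2$, so replacing $g$ by $g'$ preserves the bound on $\mathcal R$. Differentiating (3.5) at zero gives $X'(1-(\mu-\mu')X)=X+O(\varepsilon^{10}/\mu)$. This proves the estimate on $m'-m$.

It remains to bound $VE(Vu')$. Let $\nabla_a$ be the difference operator for a translation $a$ with $|a|\le C\ell$. The kernels $V_\rho=(1-\Gamma_{R,\rho}K)^{-1}$ have mass $\mu/\mu_\rho$ and satisfy $\partial_\rho V_\rho=V_\rho^2\dot\Gamma_\rho K$. Also $\|\nabla_a\dot\Gamma_\rho\|\le C|a|\rho^{-\alpha-2}$. Integration gives
$$\|\nabla_aV\|\le j^C\Lambda L^{-\min(\alpha,1)}.\tag{4.2}$$
Split $E=E_1+E_3+E_{\ge5}$ by degree. Cauchy's estimates pass the bound and the locality of $E$ to these terms. We measure each contribution in units of $\eta\|u'\|/\mu'$.

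- The term $E_{\ge5}$ gains a factor $(\|Vu'\|/h)^4\le C\Lambda^{-2}$, so it contributes $C\Lambda^{-1}$.
- The term $E_3$ is local and vanishes on constants. Up to a negligible error, $|E_3(w)_x|$ is at most $C\eta\mu^{-1}(\|w\|/h)^2$ times the oscillation of $w$ within distance $\ell$ of $x$. By (4.2), it contributes $j^CL^{-\min(\alpha,1)}$.
- The term $E_1$ is an even kernel with negligible tail beyond $\ell$. Its mass is $O(\varepsilon^4/\mu)$ and can be included in $\mathcal R$. The rest equals $-\frac12\sum_aE_1(a)\nabla_a\nabla_{-a}$. Putting one difference on each $V$, it contributes $j^CL^{-\min(\alpha,2-\alpha)}$.

The sum is at most $L^{-50\theta}$. ∎

At $t_0$, Section 3 supplies the hypotheses at $j_1$. It also supplies locality, (3.5) and the bound on $m$ at every later scale. Iterating the lemma shows that $g$ stays bounded and that, for all large $j$,
$$\|E(u)\|\le\tfrac12\varepsilon^3\|u\|/\mu\qquad(\|u\|<h,\ t=t_0).\tag{4.3}$$
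Comparing (4.1) with (3.4) at $s=h/2$ then gives $g\ge8\lambda-o(1)$.

## 5 Large fields

A function $f$ of real fields is *$(r,w)$-stable* if
$$\sum_I\Big(\prod_{i\in I}z_i\Big)f\Big(\sum_{i\in I}v_i\Big)\ne0$$
whenever the $v_i$ are nonzero real fields with supports more than $r$ apart and $|z_i|\le e^{-w(v_i)}$. The sum is over all sets of indices.

We will repeatedly use the following *replacement argument*. If $g(0)+zg(v)\ne0$ for all $|z|\le e^{-w(v)}$, then $|g(v)|\le e^{w(v)}|g(0)|$. So the measure $\delta_0+z\delta_v$ may be replaced by $\delta_0+\nu$ whenever $\int e^wd|\nu|<1$. This can be done successively on sets more than $r$ apart. The integral of $f$ remains nonzero, and the term $\nu$ multiplies it by a factor within $\int e^wd|\nu|$ of one.

Our weights are built from
$$p(v;M,\lambda)=\sup_{\varphi\in\mathbb R}\big(v\varphi-\tfrac12M\varphi^2-\lambda\varphi^4\big),$$
$$N(v)=\sum_x\max_{\operatorname{dist}(x,y)\le R}v_y^2,\qquad n(v)=R^{-d}\#\{x:\operatorname{dist}(x,\operatorname{supp}v)\le R\}.$$
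When the second argument of $p$ is in $[\mu/2,2\mu]$ and the third is in $[\lambda/2,2\lambda]$, the maximizer has size comparable to $\phi(v):=\min(|v|/\mu,|v|^{1/3})$. In this range, for $\delta_1,\delta_2\ge0$,
$$p(v;M-\delta_1,\tilde\lambda-\delta_2)-p(v;M,\tilde\lambda)\asymp\delta_1\phi(v)^2+\delta_2\phi(v)^4.\tag{5.1}$$
Cauchy–Schwarz also gives
$$|a\cdot v|\le o(1)\,(qN(v)+n(v))\qquad\text{if }\|a\|\lesssim\varepsilon^{3/2}\iota/\mu.\tag{5.2}$$

Let $C_*$ be a large constant, and then let $j_0$ be large. Starting from $\lambda_{j_0}=\lambda$ and $\Pi_{j_0}=C_*(1+\mu K)$, define
$$\lambda_{j+1}=\lambda_j-j^{-2},\qquad\Pi_{j+1}=(1+2j^{-2})\Pi_j+j^{-2}\mu'K'.$$
Thus $\lambda_j\ge\lambda/2$. The kernels $\Pi_j$ have bounded mass and decay exponentially on the scale $R_j$. Put
$$f_u(v)=\frac{F(u+v)}{F(u)}e^{-T(u)\cdot v},\qquad a(u)=\Pi_j|T(u)|^2.$$
The induction hypotheses on a parameter domain are as follows.

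- **(A)** $F\ne0$ and $\|E(u)\|\le\varepsilon^3\|u\|/\mu$ for $\|u\|<h$.
- **(B)** For $\|u\|<h$, the function $f_u$ is $(\ell,w)$-stable with $w(v)=\sum_xp(v_x;\mu-a_x(u),\lambda_j)+qN(v)+j\,n(v)$.
- **(C)** For real parameters, $Q$ has length $jR$.

**Proposition 5.1.** *Suppose that (A)–(C) hold at scale $j\ge j_0$, with $|m|\le\varepsilon^4\mu$, $|g|\le C$ and $\operatorname{Re}g\ge6\lambda$. Then they hold at scale $j+1$ after the radii of the parameter domain are multiplied by $1-Cj^{-2}$. Moreover, $|g'-g|\le\varepsilon$ and $|m'-m|\le\varepsilon^9\mu$.*

We first prove two lemmas on stable functions. We then integrate over $\zeta$, which worsens the quadratic part of the weight, and finally repair that loss using the quartic part. The first lemma is Dobrushin's deletion induction [Dob], in the form used in [BCS, Proposition 4.3], with stability in place of exact factorization.

**Lemma 5.2.** *Let $r\ge2R$ and let $f$ be $(10r,w)$-stable. Suppose that $w(\sum v_i)\le\sum\tilde w(v_i)$ whenever the supports are more than $r$ apart. Then $f$ is $(r,\tilde w+Cn)$-stable.*

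*Proof.* Fix such $v_i$ and coefficients $|z_i|\le e^{-\tilde w(v_i)-Cn(v_i)}$. Join two indices if their supports are within $10r$. The degrees satisfy $d_i\le C'n(v_i)$.

For a set $U$ of indices, let $\sigma$ be a convolution of measures $\delta_0+z\delta_v$ with $|z|\le e^{-w(v)}$. Require their supports to be more than $10r$ from each other and from those indexed by $U$. Let $Z(U;\sigma)$ be the integral of $f$ against $\sigma$ convolved with all $\delta_0+z_i\delta_{v_i}$, $i\in U$. We show by induction on $|U|$, for all such $\sigma$, that
$$Z(U;\sigma)\ne0,\qquad|Z(U;\sigma)/Z(U\setminus i;\sigma)-1|\le\tfrac12.$$
The case $U=\varnothing$ is the hypothesis. Separating the component $I$ of $i$, with closed neighbourhood $I^+$ and $v_I=\sum_{k\in I}v_k$, gives
$$Z(U;\sigma)-Z(U\setminus i;\sigma)=\sum_{I\ni i}\Big(\prod_{k\in I}z_k\Big)Z(U\setminus I^+;\sigma*\delta_{v_I}).$$
By induction and replacement, the last factor is at most $e^{w(v_I)}2^{|I^+|}|Z(U\setminus i;\sigma)|$ in modulus. Put $p_k=e^{-Cn(v_k)}2^{d_k+1}$. For large $C$ we have $p_k(3/2)^{d_k}\le1/2$. Induction on the depth of spanning trees then bounds $\sum_{I\ni i}\prod_{k\in I}p_k$ by $1/2$. ∎

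Next let the sets $Y_i$ be more than $\ell'$ apart. Let $y=\sum y_i$, where $y_i$ is a complex field supported in $Y_i$ with $\|y_i\|<r_i$. Let $\nu_i(y_i)$ be holomorphic families of measures on nonzero real fields supported in $Y_i$. For $|\omega_i|<1$ set
$$\Phi[f](y,\omega)=\int f\Big(y+\sum v_i\Big)\prod_i(\delta_0+\omega_i\nu_i(y_i))(dv_i).$$

**Lemma 5.3.** *Let $f$ be entire. Suppose that the following hold at all points $\tilde y$ within $R^{-2d}$ of such a field $y$.*

1. *$\nabla\log f$ is bounded by $R^C$ and local at range $\ell'$.*
2. *$f(\tilde y+\cdot)$ is $(\ell',w_{\tilde y})$-stable, and $w_{\tilde y}\le R^C$ on single-site fields of size at most one.*
3. *$\int e^{w_{\tilde y}}d|\nu_i(y_i)|\le e^{-2j^7}$.*

*Then $\Phi=\Phi[f]$ is zero-free, and $\Phi[\nabla f]/\Phi-\nabla\log f(y)$ is negligible. Uniformly in the other variables,*
$$\frac{\Phi(y_i,\omega_i;\cdot)}{\Phi(0,0;\cdot)}=\frac{f(y_i)}{f(0)}\,e^{\delta|Y_i|},\qquad\delta\text{ negligible}.\tag{5.3}$$

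*Proof.* Fix a site $x$ and put $b=R^{-2d}/4$. By replacement,
$$\Psi(s,z)=\log\frac{\Phi[f(\cdot+se_x)](y,z\omega)}{f(y+se_x)}$$
is holomorphic for $|s|<4b$ and $|z|<e^{j^7}$, with $\Psi(s,0)=0$.

Let $s'\in[0,b]$ and $|s|\le b$. Boundedly many $Y_i$ are within $\ell'$ of $x$, and removing their measures changes $\Phi$ by a bounded factor. After their removal, stability applies to the extra field $s'e_x$. Hence $\operatorname{Re}(\Psi(s+s',z)-\Psi(s,z))\le R^C$.

Borel–Carathéodory in $z$ shows that $\Psi_{s'}(s):=\Psi(s+s',1)-\Psi(s,1)$ is negligible. By Cauchy's estimate, so is
$$\partial_s\Psi(0,1)=b^{-1}\Big(\Psi_b(0)-\int_0^b\partial_s\Psi_{s'}(0)\,ds'\Big).$$
This is the gradient estimate. For (5.3), integrate it along $[0,y_i]$ at $\omega_i=0$, use locality, and then restore $\omega_i$. ∎

**Lemma 5.4** (Integration). *Under the hypotheses of Proposition 5.1, (3.5) holds after shrinking. At each point $u'=u-\Gamma T(u)$ with $\|u\|\le h/2$, the function $f'_{u'}$ is stable at distance $\ell'$ with weight*
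$$\sum_xp\big(v_x;(1-\delta)\mu'-(\Pi_j|T'(u')|^2)_x,\lambda_j\big)+\tfrac18q'N'(v)+An'(v),\tag{5.4}$$
*where $\delta\lesssim\varepsilon^{11/4}$ and $A\lesssim1$.*

*Proof.* Partition the variable $y$ in (2.3) into cubes of side $\ell'$, and colour them periodically with $4^d$ colours. Each cube gives an independent Gaussian field, called a *piece*. Pieces of one colour have supports more than $2\ell'$ apart.

Let $\Gamma_s$ be the covariance of the first $s$ colours, and $\Gamma^s=\Gamma_{s+1}-\Gamma_s$. For $\|u\|<3h/4$, let $f_s$ be the convolution of $f_u$ with the Gaussian of covariance $\Gamma_s$. Define
$$K_s=K(1-\Gamma_sK)^{-1},\qquad b_s=\varepsilon^{-1/2}\iota(8\Lambda)^{-s},\qquad M_s=\mu-a(u)-(1+C_sq\mu)\Gamma_s,$$
$$P_s(v)=\sup_\varphi\Big(v\cdot\varphi-\tfrac12\varphi\cdot M_s\varphi-\lambda_j\sum_x\varphi_x^4\Big),\qquad w_s=P_s+C_sqN+A_sn.$$
The constants $C_s$ and the numbers $A_s\lesssim1$ are chosen successively. Note that $0\le K_s\le K'$ entrywise. We prove that, for $\|y\|<b_s$:

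- (i) $f_s(y)\ne0$, and $e_s(y):=\nabla\log f_s(y)-K_sy$ satisfies $\|e_s(y)\|\lesssim\varepsilon^{3/2}\iota/\mu$;
- (ii) $f_s(y+\cdot)$ is stable at distance $\ell'$ with weight $\operatorname{Re}(K_sy\cdot v)+w_s(v)$.

For $s=0$, these follow from (A), (B) at $u+y$, (5.1) and (5.2). Assume them for $s$. By (2.4), $f_s(y)e^{T(u)\cdot y}$ is proportional to the partition function with couplings $J_R+\Gamma_s$ at the field $u-\Gamma_sT(u)+y$. For real data this is a ferromagnet dominated by $J_{R'}$. Lemma 3.2 and shrinking in $(t,u,y)$ therefore make $\nabla\log f_s$ local at range $\ell'$.

*Step 1: averaging the weight.* Since $a(u)\le C\varepsilon^2\mu$, we have $M_s\ge\frac34\mu'$. The Hessian of $P_s$ is $(M_s+12\lambda_j\varphi^2)^{-1}$ at the maximizer. Entrywise, it lies between $0$ and $((1-\varepsilon)\mu-(1+\varepsilon)\Gamma)^{-1}$. By Lemma 3.2, $P_s$ is therefore additive on supports more than $\ell'$ apart, up to a negligible multiple of $\sum\|v_i\|_2^2$.

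The dual form [BG] of Talagrand's inequality [Tal] states that, for a standard Gaussian $\xi$,
$$\log\mathbb Ee^{H(\xi)}\le\mathbb E\sup_{\xi'}\big(H(\xi+\xi')-\tfrac12|\xi'|^2\big).$$
Let $\zeta$ be the sum of $k_0$ pieces of the next colour. By (2.3) and Cauchy–Schwarz in $\rho$, shifting the noise by $\xi'$ shifts $\zeta$ by a field $\zeta'$ with $N(\zeta')\le C\mu|\xi'|^2$. Put $\bar w=w_s+qN+3j^7n$. Optimizing over $\xi'$ gives
$$\log\mathbb Ee^{\bar w(v+\zeta)}\le\mathbb EP_{s+1}(v+\zeta)+CqN(v)+Cq\,\mathbb EN(\zeta)+L^C(n(v)+k_0).$$
Now $\mathbb EN(\zeta)\lesssim k_0\mu$, the field $\zeta$ is centred, and $D^2P_{s+1}\le2/\mu'$. Thus
$$\log\mathbb Ee^{\bar w(v+\zeta)}\le P_{s+1}(v)+CqN(v)+L^C(n(v)+k_0).\tag{5.5}$$

For one piece and $v=0$, the same computation applies to $(1+1/(8\Lambda))\bar w$, since the resulting quadratic form is still at least $\mu'/2$. Hölder's inequality and the Gaussian tail give
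$$\mathbb E\big[(1+\|\zeta\|)e^{\bar w(\zeta)};\ \|\zeta\|>b_s/400\big]\le e^{-\varepsilon^{-1/2}}.\tag{5.6}$$

*Step 2: separated pieces.* Given $\|y'\|<b_{s+1}$, put $\hat y=(1-\Gamma^sK_s)^{-1}y'$. Then $\|\hat y\|<b_s/8$ and $K_s\hat y=K_{s+1}y'$. Let $f(v)=f_s(\hat y+v)e^{-K_s\hat y\cdot v}$. By (2.4), with $\zeta$ the sum of all pieces of the next colour,
$$f_{s+1}(y'+v)\propto e^{K_{s+1}y'\cdot v}\,\mathbb Ef(v+\zeta).\tag{5.7}$$

Let $\pi_i$ be the laws of these pieces and $Y_i$ their supports. Let $\pi_i^{\rm tail}$ be the restriction to the event in (5.6). Take
$$r_i=b_s/4,\qquad\nu_i(y_i)(dv)=e^{j^7}e^{-K_sy_i\cdot v}\pi_i^{\rm tail}(dv).$$
Lemma 5.3 applies by (ii), (5.2), (5.6) and the decay of $K_s$.

Integration against $\pi_i+z\delta_0$ is integration of $\Phi$ against
$$\kappa_i=(\pi_i-\pi_i^{\rm tail})\otimes\delta_0+2e^{-j^7}(\delta_{(0,1/2)}-\delta_{(0,0)})+z\delta_{(0,0)}.$$
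By (i) and (5.3), every section equals $e^{y_i\cdot K_sy_i/2}(1+o(1))$, because $\|e_s\|\,\|y_i\|_1\lesssim\varepsilon$. For real $y_i$ this exponential is at least one. On the first part of $\kappa_i$ we have $\Delta\le1/25$. Hence (2.5) holds for $|z|\le1/2$.

Lemma 2.2 now shows that the integral of $f$ against any family of the measures $\pi_i+z_i\delta_0$, $|z_i|\le1/2$, is nonzero. We may also include measures $\delta_0+z\delta_v$ with $|z|\le e^{-\bar w(v)}$, provided all supports remain more than $\ell'$ apart. Indeed, each is an extra set in Lemma 5.3, with $\nu=2z\delta_v$ and its variables held at $(0,1/2)$.

To obtain (i), put $\tilde f(v)=\nabla f(v)-(K_sv)f(v)$. Lemma 5.3 and (5.6) bound $\Phi[\tilde f]/\Phi$ by $\sup\|e_s\|$ plus a negligible term. By Lemma 2.2, $\mathbb E\tilde f(\zeta)/\mathbb Ef(\zeta)$ obeys the same bound. Gaussian integration by parts identifies this ratio with $(1-K_s\Gamma^s)e_{s+1}(y')$. Since $\|(1-K_s\Gamma^s)^{-1}\|\le\Lambda$, (i) follows.

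*Step 3: stability.* Let the $v_i$ have supports more than $10\ell'$ apart. Attach to each support the $k_i\le Cn(v_i)$ pieces within distance $\ell'$, and let $\zeta_i$ be their sum. The enlarged sets and the remaining pieces are more than $\ell'$ apart.

Integrate the remaining pieces, and apply replacement to one enlarged set at a time. By Step 2, the resulting function $g$ of the field on that set satisfies
$$|g(v)|\le e^{\bar w(v)}|g(0)|,\qquad|\mathbb Eg(\zeta_i)|\ge2^{-k_i}|g(0)|.$$
For the second bound, give all attached pieces the same $z$. The integral is then a polynomial without zeros in $|z|\le1/2$, with leading coefficient $g(0)$ and constant term $\mathbb Eg(\zeta_i)$.

It follows that $\mathbb E[g(\zeta_i)+zg(v_i+\zeta_i)]\ne0$ when $|z|\,2^{k_i}\mathbb Ee^{\bar w(v_i+\zeta_i)}<1$. With (5.5) and (5.7), this gives stability at distance $10\ell'$. Lemma 5.2 and the approximate additivity of $P_{s+1}$ give (ii).

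Finally take $s=4^d$ and $y=0$. Statement (i) bounds $T'(u')-T(u)$ and implies (3.5). As quadratic forms, $\Gamma\le\mu-\mu'$, so $M_s\ge\mu'-a(u)-Cq\mu^2$. Replacing $T(u)$ by $T'(u')$ changes $a(u)$ by at most $\varepsilon^3\mu$, and (5.2) absorbs the change in the linear term. Since $q=o(q')$, $N\le N'$ and $n\lesssim n'$, we obtain (5.4). ∎

*Proof of Proposition 5.1.* Lemma 3.2 gives (C). Lemmas 5.4 and 4.1 give the bounds on $g'$ and $m'$, and give both (A) and (5.4) on the ball of radius $3h'$. After shrinking, $T'$ is local at range $\ell'/2$ on the ball of radius $2h'$.

It remains to improve (5.4) to (B). From now on we drop the primes. Fix $\|u\|<h$ and write
$$e=j^{-2},\qquad a=\Pi_j|T(u)|^2,\qquad\bar a=\mu K|T(u)|^2,\qquad M_x=\mu-(1+e)a_x.$$
Given a real field $v$, choose a dyadic threshold $\tau\in[\varepsilon^{1.3}\mu^{3/2},\varepsilon^{1.2}\mu^{3/2}]$. There are at least $cj^5$ choices. Let $v^-$ be $v$ clipped to $[-\tau,\tau]$, and put
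$$v^+=v-v^-,\qquad\vartheta=\tau/\mu,\qquad\phi_x=\phi(v_x),\qquad\mathcal E_\tau=\sum_{x:|v_x|>\tau}\vartheta\big(\phi_x^3+(a_x+\bar a_x)\phi_x\big).$$
Note that $\vartheta\le\phi_x$ in this sum.

*Step 1: the part above the threshold.* Let the $v_i$ have supports $Y_i$ more than $\ell$ apart, each with its own threshold $\tau_i$. Apply Lemma 5.3 to $f_u$ with $r_i=2\tau_i$. We omit the index on $v$ and $\tau$. If $v^+=0$, take $\nu_i=0$ and $W=0$. Otherwise take
$$\nu_i(y_i)=e^{-W-(T(u+y_i)-T(u))\cdot v^+}\delta_{v^+},\qquad W=\sum_xp(v_x^+;M_x,\lambda_j)+Ce^{-1}\mathcal E_\tau+\tfrac12qN(v).$$

We check condition 3 using (5.4) at $u+\tilde y$. On $Y_i$, locality gives $\Pi_j|T(u+\tilde y)|^2\le(1+e)a+Ce^{-1}\vartheta^2$. Also $\delta\mu\le\vartheta^2$. Thus (5.1) bounds the first sum in (5.4) by the first two terms of $W$. Next,
$$qN(v)\ge q\tau^2R^dn(v^+)\ge\varepsilon^{-1}n(v^+).$$
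So the last term of $W$ absorbs $\frac18qN(v^+)$, $An(v^+)$ and $2j^7$. By (5.2), it also absorbs the effect of the other sets on the linear term.

If $v^+\ne0$, evaluation at $v$ corresponds to the measure
$$2e^{W+(T(u+v^-)-T(u))\cdot v^+}\big(\delta_{(v^-,1/2)}-\delta_{(v^-,0)}\big).$$
If $v^+=0$, it corresponds to $\delta_{(v^-,0)}$. By (5.3) and Lemma 2.2, $f_u$ is therefore stable with weight $\min_\tau\Sigma_\tau+Cn(v)$, where
$$\Sigma_\tau=\log|f_u(v^-)|+\operatorname{Re}\big[(T(u+v^-)-T(u))\cdot v^+\big]+W.$$

*Step 2: recombining the two parts.* Put $\varphi^-=Kv^-$, so that $\|\varphi^-\|\le\vartheta$. The symmetric matrix $DE$ has norm at most $C\varepsilon^3/\mu$ on $\ell^\infty$, and hence on $\ell^2$. Also $|Ku|^2\le2|T(u)|^2+C\varepsilon^6\mu$. Since $\operatorname{Re}g\ge5\lambda$ and $a\ge C_*|T(u)|^2$, integrating (4.1) and using Young's inequality gives
$$\log|f_u(v^-)|\le\tfrac12v^-\cdot\varphi^--\sum_xU_x(\varphi^-_x)+o(q)N(v),\qquad U_x(\varphi):=\lambda_j\varphi^4-\tfrac12(1+e)a_x\varphi^2.$$
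Similarly,
$$\operatorname{Re}\big[(T(u+v^-)-T(u))\cdot v^+\big]\le\varphi^-\cdot v^++C\mathcal E_\tau+o(q)N(v).$$
Here the cubic term contributes at most $C(\bar a_x+\vartheta^2)\vartheta|v_x^+|/\mu$ at $x$. This belongs to $C\mathcal E_\tau$ if $|v_x|\le\mu^{3/2}$, and is $o(q)v_x^2$ otherwise.

Let $\varphi_x^+$ be the maximizer in $p(v_x^+;M_x,\lambda_j)$, and put $\varphi=\varphi^-+\varphi^+$. Then
$$v\cdot\varphi-\tfrac\mu2\|\varphi\|_2^2-\Big(\tfrac12v^-\cdot\varphi^-+\varphi^-\cdot v^++v^+\cdot\varphi^+-\tfrac\mu2\|\varphi^+\|_2^2\Big)=\tfrac12(v^--\mu\varphi^-)\cdot\varphi^-+(v^--\mu\varphi^-)\cdot\varphi^+.$$
The first term on the right is nonnegative because $0\le K\le1/\mu$ as an operator. The second is nonnegative site by site: where $\varphi_x^+\ne0$, we have $v_x^-=\tau\operatorname{sgn}\varphi_x^+$ and $|\mu\varphi_x^-|\le\tau$. Furthermore,
$$\sum_x\big(U_x(\varphi_x)-U_x(\varphi_x^-)-U_x(\varphi_x^+)\big)\le C\mathcal E_\tau.$$
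Using $\varphi$ as a test point in $p$, we conclude that
$$\Sigma_\tau\le\sum_xp(v_x;M_x,\lambda_j)+Ce^{-1}\mathcal E_\tau+\tfrac34qN(v).$$

The sum of $\vartheta$ over the thresholds below $|v_x|$ is at most $2\phi_x$. Some threshold therefore satisfies
$$Ce^{-1}\mathcal E_\tau\le Cj^{-3}\sum_x\big(\phi_x^4+(a_x+\bar a_x)\phi_x^2\big).$$
By (5.1), this is absorbed by lowering $\lambda_j$ by $e$ and $M_x$ by $e(a_x+\bar a_x)$. These are exactly the definitions of $\lambda_{j+1}$ and $\Pi_{j+1}$, so (B) follows. ∎

## 6 The first scale

**Lemma 6.1.** *If $j=j_0$ is large, then (A)–(C) hold on a complex ball about $t_0$ whose radius does not depend on the torus. On this ball $|m|\le\varepsilon^4\mu$, $|g|\le C$ and $\operatorname{Re}g\ge7\lambda$.*

*Proof.* We first allow complex couplings. If $\cosh2z=e^{2b}$, then $e^{b\sigma_x\sigma_y}$ is proportional to $e^{z(\sigma_x+\sigma_y)}+e^{-z(\sigma_x+\sigma_y)}$. Give each bond of $J_R$ a field variable in a disc so small that the total perturbation at each site is below $y_j/2$. The sections are $1+O(|\omega|)$, so (2.5) holds for $\delta_z+\delta_{-z}$ when $z$ is small.

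By Lemma 2.2, small complex changes of the couplings preserve nonvanishing and the bound $\|T\|\le C$ on half the tube. Cauchy's estimate then shows that $T$ converges to its value at $t_0$ as $t\to t_0$, uniformly in the torus, on
$$\mathcal O=\{\|\operatorname{Re}u\|<3,\ \|\operatorname{Im}u\|<y_j/4\}.$$
Choose the ball so small that the difference is negligible. Then (4.3) gives (A) and the bounds on $g$, and (3.1) gives the bound on $m$. The consequence of (2.1) gives (C). At $t_0$, (2.2) and the three-lines theorem make $T$ local at range $\ell$ on $\mathcal O$, and this persists on the ball.

We next bound $f_u(v)$ at $t_0$, for real $v$ and $\|u\|<h$. Let $v^s$ be $v$ clipped to $[-s,s]$, and put $\mathcal D(s)=T(u+v^s)-T(u)-T(v^s)$. Monotonicity gives $|T(v^s)_x|\le T(s)$. Integrating along $s\mapsto v^s$ and using (3.4), we find
$$\log|f_u(v)|\le\sum_xp(v_x;(1-\varepsilon^3)\mu,2\lambda)+\sum_x\int_0^{|v_x|}|\mathcal D(s)_x|\,ds.$$

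For $s>y_j/4$, Lemma 3.3 gives $\|\mathcal D(s)\|\le Ch/\mu$. For smaller $s$ use (4.1), in which the linear terms cancel. By (4.3), $E_3$ has norm at most $C\varepsilon/\mu^4$. By Lemma 3.3, $\|E_{\ge5}(w)\|\lesssim\|w\|^5/\mu^7$ for $\|w\|\le3y_j/4$. With $\hat a=\mu K|Ku|^2$, Cauchy's estimates give
$$|\mathcal D(s)_x|\le C\frac{\hat a_xs}{\mu^2}+C\frac{\hat a_x^{1/2}s^2}{\mu^3}+C\frac{\varepsilon hs(h+s)}{\mu^4}+L^C\frac{hs(h+s)^3}{\mu^7}.$$
The integral at $x$ is thus at most
$$C\hat a_x\phi(v_x)^2+C\hat a_x^{1/2}\phi(v_x)^3+o(1)\phi(v_x)^4+o(q)v_x^2.$$
Young's inequality and (5.1), with $C_*$ large, yield
$$\log|f_u(v)|\le\sum_xp(v_x;\mu-a_x(u),\lambda)+o(q)N(v).\tag{6.1}$$
By (5.2), this remains true on the parameter ball for $\|v\|\le1$, with $n(v)$ added on the right.

To prove (B), take fields with supports $Y_i$ more than $\ell$ apart. Apply Lemma 2.2 to $\Phi=f_u(\sum y_i)$, where $y_i$ is supported in $Y_i$ with $\|\operatorname{Re}y_i\|<2$ and $\|\operatorname{Im}y_i\|<y_j/8$. By locality, the sections are bounded by $|f_u(y_i)|e^{\delta\|y_i\|_1}$ with $\delta$ negligible.

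At a site where $|v_x|>1$, write $e^{\sqrt\beta v_x\sigma_x}$ as a linear combination of $e^{\pm\sqrt\beta\sigma_x}$. This expresses evaluation at $v$ through evaluations at real fields $\tilde v$ with $|\tilde v|\le\min(|v|,1)$. Since $q\to\infty$, the coefficients have total modulus at most
$$\exp\Big(C\sum_{|v_x|>1}|v_x|\Big)\le e^{o(q)N(v)}.$$
Finally,
$$\Delta(\tilde v)\le e^{C(1+\|v\|/y_j)}\le Ce^{o(q)N(v)},$$
because $N(v)\ge R^d\|v\|^2$ and $qR^dy_j^2\to\infty$. Together with (6.1), these bounds verify (2.5) for the coefficients allowed in (B). ∎

## 7 The critical surface

*Proof of Theorem 1.1.* Put $b_j=\varepsilon_j^4\mu_j$. The increments of $g$ are summable, so the conditions on $g$ persist at every scale. Proposition 5.1 can therefore be iterated as long as we keep $|m_j|\le b_j$.

We first reach a ball of radius comparable to $b_j$. Suppose that the hypotheses hold on $|t-t_0|<r_j$. Then $|m_{j+1}|\le2b_j$ on the half ball. By (3.1) and Cauchy's estimate,
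$$|m_{j+1}(t)|\le o(b_{j+1})+C|t-t_0|+Cb_j|t-t_0|^2/r_j^2\qquad(|t-t_0|\le r_j/4).$$
We may thus continue with
$$r_{j+1}=c\min\{b_{j+1},\,r_j(b_{j+1}/b_j)^{1/2}\}.$$
Since $b_j/b_{j+1}\to\infty$, we reach $r_j=cb_j$ at a scale that does not depend on $k$ or on the torus.

At that scale, $|\partial_\beta m_j(t_0)|\ge c$ and the second derivatives of $m_j$ are at most $C/b_j$ on the half ball. The inverse function theorem lets us use $(\mathbf J,m_j)$ as coordinates on
$$\{|\mathbf J-\mathbf J_0|<c'b_j\}\times\{|m_j|<c'b_j\}.$$
The inverse sends real points to real points, so this is a parameter domain.

From now on $m_{j+1}=m_j+O(\varepsilon_j^9\mu_j)$, and this error is $o(b_{j+1})$. For each $\mathbf J$, Rouché's theorem lets us replace the coordinate $m_j$ by $m_{j+1}$ on the disc of radius $c'b_{j+1}$. The change is holomorphic and, by uniqueness, preserves real points. The radius in $\mathbf J$ loses only a factor $1-Cj^{-2}$ at each scale. It therefore stays above some $\rho>0$ independent of $k$.

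Let $\beta_k(\mathbf J)$ be the value of $\beta$ at $m_k=c'b_k/2$. These functions are holomorphic and uniformly bounded on $|\mathbf J-\mathbf J_0|<\rho$. For real $\mathbf J$ and a sufficiently large torus, the infinite-volume model at $(\beta_k(\mathbf J),\mathbf J)$ satisfies
$$\mu_k<\frac1{\beta_k\chi_{R_k}}<2\mu_k.$$
The first inequality and the upper bound in (3.3) show that the untruncated susceptibility is finite. Hence $\beta_k(\mathbf J)\le\beta_c(\mathbf J)$. The second shows that this susceptibility tends to infinity with $k$. Hence $\beta_k(\mathbf J)\to\beta_c(\mathbf J)$.

By Vitali's theorem, the $\beta_k$ converge on the complex ball to a holomorphic extension of $\beta_c$. Since $\mathbf J_0$ was arbitrary, the theorem follows. ∎

## References

- [ABF] M. Aizenman, D. Barsky, R. Fernández. The phase transition in a general class of Ising-type models is sharp. J. Stat. Phys. **47** (1987).
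- [AF1] M. Aizenman, R. Fernández. On the critical behavior of the magnetization in high-dimensional Ising models. J. Stat. Phys. **44** (1986).
- [AF2] M. Aizenman, R. Fernández. Critical exponents for long-range interactions. Lett. Math. Phys. **16** (1988).
- [Aiz] M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. Comm. Math. Phys. **86** (1982).
- [BCS] N. Borgnia, J.-H. Chung, J. Shapiro. Comparing the Lee–Yang gap with the mass gap in the sub-critical planar Ising model. arXiv preprint (2026).
- [BG] S. Bobkov, F. Götze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. J. Funct. Anal. **163** (1999).
- [BGK] C. Bezuidenhout, G. Grimmett, H. Kesten. Strict inequality for critical values of Potts models and random-cluster processes. Comm. Math. Phys. **158** (1993).
- [BS] P. Bleher, Ya. Sinai. Investigation of the critical point in models of the type of Dyson's hierarchical models. Comm. Math. Phys. **33** (1973).
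- [BY] D. Brydges, H.-T. Yau. Grad $\phi$ perturbations of massless Gaussian fields. Comm. Math. Phys. **129** (1990).
- [CD] D. Cimasoni, H. Duminil-Copin. The critical temperature for the Ising model on planar doubly periodic graphs. Electron. J. Probab. **18** (2013).
- [CDa] J. Conlon, M. Dabkowski. Extensions of the Brascamp–Lieb inequality and the dipole gas. arXiv:2412.05122.
- [Dob] R. Dobrushin. Estimates of semi-invariants for the Ising model at low temperatures. Amer. Math. Soc. Transl. Ser. 2 **177** (1996).
- [DSS] J. Ding, J. Song, R. Sun. A new correlation inequality for Ising models with external fields. Probab. Theory Related Fields **186** (2023).
- [Dys] F. Dyson. Existence of a phase-transition in a one-dimensional Ising ferromagnet. Comm. Math. Phys. **12** (1969).
- [FMRS] J. Feldman, J. Magnen, V. Rivasseau, R. Sénéor. Construction and Borel summability of infrared $\Phi^4_4$ by a phase space expansion. Comm. Math. Phys. **109** (1987).
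- [GGM] A. Giuliani, R. Greenblatt, V. Mastropietro. The scaling limit of the energy correlations in non-integrable Ising models. J. Math. Phys. **53** (2012).
- [GK] K. Gawędzki, A. Kupiainen. Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model. Comm. Math. Phys. **99** (1985).
- [Gri] R. Griffiths. Dependence of critical indices on a parameter. Phys. Rev. Lett. **24** (1970).
- [Hut] T. Hutchcroft. Critical long-range percolation I: high effective dimension. arXiv preprint (2025).
- [Leb] J. Lebowitz. GHS and other inequalities. Comm. Math. Phys. **35** (1974).
- [OP] E. Olivieri, P. Picco. Cluster expansion for $d$-dimensional lattice systems and finite-volume factorization properties. J. Stat. Phys. **59** (1990).
- [Ott] S. Ott. Weak mixing and analyticity of the pressure in the Ising model. Comm. Math. Phys. **377** (2020).
- [Pan] R. Panis. Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four. arXiv:2309.05797.
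- [Par] G. Parisi. On complex probabilities. Phys. Lett. B **131** (1983).
- [Sim] B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. Comm. Math. Phys. **77** (1980).
- [Tal] M. Talagrand. Transportation cost for Gaussian and other product measures. Geom. Funct. Anal. **6** (1996).
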